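\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{\bf Example}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{\bf Definition}
\newtheorem{conjecture}[theorem]{\bf Conjecture}

\def\reg{\operatorname{reg}}
\def\Pic{\operatorname{Pic}}
\def\Sym{\operatorname{Sym}}
\def\Ch{\operatorname{Ch}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\W{{\mathcal W}}

\begin{document}

\title[Secant lines and the regularity conjecture]{Secant lines and the regularity conjecture for smooth varieties of large degree}
\author{Claude}
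\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X \subseteq \PP^r$ be a smooth nondegenerate complex projective variety of degree $d$. We show that the regularity of $X$ can be close to $d$ only if some line meets $X$ with multiplicity close to $d$. As a consequence, the Eisenbud--Goto conjecture holds, in every dimension, for all smooth varieties of Picard number one and degree at least $r^{34}$. In the Barth--Larsen range $r \le 2\dim X - 2$, it holds outside finitely many families in each dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X \subseteq \PP^r$ be a smooth, irreducible, nondegenerate complex projective variety of dimension $n$, codimension $e \ge 2$ and degree $d$. Let $R = \bigoplus_q H^0(\O_X(q))$, and let $I \subseteq R$ be the ideal generated by the linear forms of $\PP^r$. Eisenbud and Harris \cite{EH}, H\`a \cite{Ha} and Chardin \cite{Ch} describe the high powers of an ideal generated in one degree through the local behavior of the map given by its generators. Here that map is an embedding, and $I^q = R_{\ge q}$ for $q \gg 0$. The question that remains is where this behavior begins. The equality holds for $q \ge \reg(X) - 1$, where $\reg(X)$ is the regularity of the ideal sheaf of $X$, and the expected answer is the following.

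\begin{conjecture}[Eisenbud--Goto \cite{EG}] \label{conj}
We have $\reg(X) \le d - e + 1$.
\end{conjecture}

This is a theorem for curves \cite{GLP} and for smooth surfaces \cite{L1}, and it fails for singular varieties \cite{MP}. For smooth varieties of small dimension, Kwak \cite{Kw} proved it up to an additive constant. The conjecture of Beheshti and Eisenbud on fibers of generic projections \cite{BE}, which is discussed in \cite{EH, Ha}, was motivated in part by extending that approach. In arbitrary dimension, Kwak and Park \cite{KP} proved the predicted bound $\reg(\O_X) \le d-e$. For $\reg(X)$ itself, the general bounds in the literature are multiples of $d$: Mumford's bound $(n+1)(d-2)+2$ from \cite{BM}, its refinement in \cite{BEL}, and the bound $n(d-2)+1$ from \cite{KP}.

The basic source of large regularity is a line meeting $X$ in many points. For a line $L \subseteq \PP^r$, let
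$$\ell(L) = \begin{cases} \operatorname{length}(X \cap L) & \text{if } L \not\subseteq X, \\ K_X \cdot L + n + 2 & \text{if } L \subseteq X, \end{cases}$$
and let $\ell(X)$ be the maximum of these numbers. We shall see that $d - \ell(L)$ is the degree of the projection of $X$ from $L$. If $L \not\subseteq X$, then $\reg(X) \ge \ell(L)$. For curves, the converse principle that nearly maximal regularity comes from a secant line goes back to \cite{GLP}. In higher dimension, Bertin \cite{Be} classified the varieties with a $(d-e+1)$-secant line. Our first main result deduces the existence of a long secant line from the regularity, in every dimension.

\begin{theorem}[Theorem \ref{thm.secant}] \label{intro.secant}
We have
$$\reg(X) \le d - \frac{d - \ell(X)}{r} + 2r^3 \sqrt{d}.$$
\end{theorem}

A long secant line forces $X$ to carry a divisor class of small degree. This restricts the possible counterexamples to Conjecture \ref{conj}. We write $H$ for the hyperplane class.

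\begin{theorem}[Theorem \ref{thm.structure}] \label{intro.structure}
Assume that $d > 144r^8$. Then Conjecture \ref{conj} holds for $X$ unless there is a line $L$ with $\ell(L) \ge d - 3r^4\sqrt d$. If such a line is not contained in $X$, and $n \ge 3$, then $X$ has a divisor $A$ with
$$0 < A \cdot H^{n-1} \le 6r^4 \sqrt{d} \quad \text{and} \quad A^2 \cdot H^{n-2} \ge 0.$$
\end{theorem}

Neither kind of line can occur when the Picard number is one and the degree is large. Thus we obtain the conjecture for these varieties.

\begin{theorem}[Theorem \ref{thm.picard}] \label{intro.picard}
We have $\reg(X) \le d-e+1$ in each of the following cases.
\begin{enumerate}
\item $X$ has Picard number one and $d \ge r^{34}$.
\item $r \le 2n-2$ and $d > 144r^8$.
\end{enumerate}
In particular, for each $n$, only finitely many families of smooth $n$-folds of codimension at most $n-2$ can violate Conjecture \ref{conj}.
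\end{theorem}

No linear normality and no genericity of the embedding is assumed. We do not prove Conjecture \ref{conj} in full. Our results leave open the varieties of small degree, and those having a line as in Theorem \ref{intro.structure}. The constants have not been optimized.

Our method is to compare $\reg(X)$ with the largest ratio $\sigma(X)$ between the intersection multiplicity of a curve with $X$ and the degree of the curve. This is a variant of the $s$-invariant studied in \cite{Pa, CEL}. The vanishing theorem of \cite{BEL} spends one multiple of such a slope for each of the $e$ local equations of $X$. We spend it only once. A general projection of $X$ to $\PP^{n+2}$ lies on a hypersurface of degree at most $r\sqrt d$. On any given variety mapping to $\PP^r$, a suitable polar of this hypersurface trivializes all but one of the conormal directions of $X$. Cutting by these polars, as in the method of Kawamata and Shokurov, gives $\reg(X) \le \sigma(X) + 2r^3\sqrt d$. We then bound $\sigma(X)$ in terms of lines by taking a leading coefficient of the Chow form along a curve, in the spirit of \cite{CH, Mu}. The divisor $A$ comes from Lazarsfeld's argument for the gonality of complete intersection curves \cite[Section 4]{L2}.

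The paper is organized as follows. In Section \ref{section.polar} we prove the bound in terms of $\sigma(X)$. In Section \ref{section.chow} we pass from curves to lines. In the last section we apply the result to Conjecture \ref{conj}.

\section{Polar hypersurfaces and a vanishing theorem} \label{section.polar}

In this section we bound the regularity by intersection numbers with curves. Let $\PP^r$ be the space of lines in $V = \CC^{r+1}$. Let $\I$ be the ideal sheaf of $X$ and let $N$ be its normal bundle. The bundle $N(-1)$ is a quotient of $V \otimes \O_X$, and its determinant is
$$K' = K_X + (n+1)H.$$
Pullbacks of $H$ and $K'$ are denoted by the same letters.

\begin{defn}
Let $\gamma: T \rightarrow \PP^r$ be a nonconstant morphism from a smooth projective curve, and let $\deg \gamma = \deg \gamma^*H$. Set $\ell(\gamma) = \operatorname{length} \gamma^{-1}(X)$ if $\gamma(T) \not\subseteq X$, and $\ell(\gamma) = \deg \gamma^*(K'+H)$ if $\gamma(T) \subseteq X$. We define
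$$\sigma = \sigma(X) = \sup_\gamma \frac{\ell(\gamma)}{\deg \gamma}.$$
\end{defn}

For lines, this agrees with the earlier definition of $\ell$. Proposition \ref{prop.chow}, whose proof does not use this section, shows that $\sigma \le d$.

Let $Y$ be a smooth connected projective variety, and let $\phi: Y \rightarrow \PP^r$ be a morphism. After blowing up $Y$, we are in one of two cases.
\begin{enumerate}
\item[(I)] $\phi(Y) \not\subseteq X$ and $\I \cdot \O_Y = \O_Y(-E)$ for an effective divisor $E$. We let $\W$ be the kernel of the surjection $(\phi|_E)^*N^*(1) \rightarrow \O_E(H-E)$. It is a vector bundle of rank $e-1$ on the scheme $E$.
\item[(II)] $\phi(Y) \subseteq X$. We let $\W = \phi^*N^*(1)$, a vector bundle of rank $e$ on $Y$.
\end{enumerate}

\begin{lemma} \label{lem.nef}
In case {\rm (I)}, $\sigma H - E$ is nef. In case {\rm (II)}, $\sigma H - K'$ is nef.
\end{lemma}

\begin{proof}
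Only the curves $T \rightarrow E$ in case (I) need an argument. On such a curve, $\O(E-H)$ is a subbundle of the globally generated bundle $N(-1)$. Hence $(E-H) \cdot T \le K' \cdot T$, and so $E \cdot T \le \sigma H \cdot T$.
\end{proof}

In both cases $\W$ is a subbundle of the trivial bundle with fiber $V^*$. Thus, vectors $v_1, \dots, v_{e-1} \in V$ define a map
$$\beta: \W \longrightarrow \O^{\,e-1}, \qquad F \longmapsto (\partial_{v_1}F, \dots, \partial_{v_{e-1}}F),$$
of bundles on $E$ or on $Y$, respectively. Let $m = \dim Y$. Since $\W^*$ is generated by $V$, for general $v_j$ the locus where $\beta$ has rank less than $e-1$ has dimension at most $m-2$. The next lemma, which is the main point of this section, says that this locus lies on a hypersurface of small degree, scheme-theoretically. Set $t = \lfloor r\sqrt d \rfloor$.

We shall use the following fact \cite{BKM, HU}. If $M$ is a generic $e \times q$ matrix with $q \le e$, and $x$ is a generic column of length $q$, then the ideal $I_1(Mx) + I_q(M)$ is perfect of grade $e$. Consequently, a proper specialization of it in a regular local ring has height at most $e$, and is Cohen--Macaulay if its height is $e$.

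\begin{lemma} \label{lem.polar}
For suitable general $v_1, \dots, v_{e-1}$, there is a form $g$ of degree at most $t$, not vanishing identically on $\phi(Y)$, whose pullback lies in the ideal of $(e-1)$-minors of $\beta$. This is an ideal of $\O_E$ in case {\rm (I)}, and of $\O_Y$ in case {\rm (II)}.
\end{lemma}

\begin{proof}
Choose $v_1, \dots, v_{e-2}$ general. The forms of degree $t$ that are invariant under translation by these vectors make up a space of dimension $\binom{t+n+2}{n+2}$. Induction on general hyperplane sections gives $h^0(\O_X(t)) \le d\binom{t+n}{n}$. As $t+1 > (n+2)\sqrt d$, the first number exceeds the second. So there is a nonzero invariant form $f$ of degree $t$ that vanishes on $X$.

Now choose $v = v_{e-1}$ general, so that $f(v) \ne 0$. Let $j$ be the least integer such that $g = \partial_v^j f$ does not vanish identically on $\phi(Y)$. It exists because $\partial_v^t f$ is a nonzero constant.

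Cover $Y$ by finitely many open sets $U$ on which $\phi$ lifts to a map $y: U \rightarrow V \setminus \{0\}$. On $U \times \mathbb{A}^{e-1}$, with coordinates $s = (s_1, \dots, s_{e-1})$, put
$$z = y + s_1v_1 + \dots + s_{e-1}v_{e-1}.$$
Let $\widehat X \subseteq V$ be the cone over $X$. For fixed $y$ and fixed $s \ne 0$, the map sending $(v_1, \dots, v_{e-1})$ to $z$ is an affine linear surjection. Therefore, for general $v_i$,
\begin{align}
\dim \{ (y,s) ~|~ s \ne 0, \ s_{e-1} = 0, \ z \in \widehat X \} \le m + (e-2) - e = m-2. \label{eq.dim}
\end{align}

Fix a point $y_0$ of $E$ in case (I), or of $Y$ in case (II). Let $S$ be the local ring of $U \times \mathbb{A}^{e-1}$ at $(y_0, 0)$, and let $\mathfrak a \subseteq S$ be the ideal of $z^{-1}(\widehat X)$. It has $e$ generators $F_1, \dots, F_e$, which we view as a column $F$.

In case (I), let $\epsilon$ be a local equation of $E$. We can choose the generators so that $F_1 \equiv \epsilon$ and $F_2 \equiv \dots \equiv F_e \equiv 0$ modulo $(s)$. Then $F = Mx$, where $x = (\epsilon, s)$ and $M$ is an $e \times e$ matrix with first column $(1, 0, \dots, 0)$. Modulo $(\epsilon, s)$, the determinant of $M$ is $\det \beta$.

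In case (II), we have $F = Mx$, where $x = s$ and $M$ is an $e \times (e-1)$ matrix that reduces modulo $(s)$ to a matrix of $\beta$.

In both cases let $\mathfrak b$ be the sum of $\mathfrak a$ and the ideal of maximal minors of $M$. It suffices to show that $g(y) \in \mathfrak b + (s)$, and we may assume that $\mathfrak b \ne S$. Inside $\{s = 0\}$, the zero set of $\mathfrak b$ is the degeneracy locus of $\beta$. Together with (\ref{eq.dim}), this shows that
$$\dim S/(\mathfrak b, s_{e-1}) \le m-2 = \dim S - (e+1).$$
Hence $\mathfrak b$ has height $e$, the ring $S/\mathfrak b$ is Cohen--Macaulay, and $s_{e-1}$ is a nonzerodivisor on it.

Finally, $f(z) \in \mathfrak a$ because $f$ vanishes on $X$. By the invariance of $f$ and Taylor's formula,
$$f(z) = f(y + s_{e-1}v) = s_{e-1}^{\,j}\, \widetilde f, \qquad \text{where } \widetilde f \equiv g(y)/j! \pmod{s_{e-1}}.$$
It follows that $\widetilde f \in \mathfrak b$, and so $g(y) \in \mathfrak b + (s)$.
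\end{proof}

We write $\I_Y = \mathbf{L}\phi^*\I$ for the derived pullback of $\I$. It is a complex concentrated in cohomological degrees at most $0$.

\begin{lemma} \label{lem.factor}
Let $g$ be as in Lemma \ref{lem.polar}, and let $u = \deg g$. After blowing up $Y$ further, $\I_Y$ is an iterated extension of at most $2e$ complexes $\mathcal P[i]$, where $i \ge 0$ and $\mathcal P$ is a sheaf with the following property. The multiplication $g: \mathcal P(-u) \rightarrow \mathcal P$ factors through a direct sum of copies of a sheaf $\M(-b)$, where $0 \le b \le u+e$ and $\M$ is one of
$$\O_Y, \quad \O_Y(-E), \quad \O_E, \quad \O_Y(-K').$$
\end{lemma}

\begin{proof}
In case (I), $\mathbf{L}\phi^*\O_X$ is locally the Koszul complex on $(\epsilon, 0, \dots, 0)$. Its $j$-th homology is $(\wedge^j\W)(-j)$. Thus $\I_Y$ is an iterated extension of $\O_Y(-E)$ and of the complexes $(\wedge^j\W)(-j)[j-1]$ for $1 \le j \le e-1$. The first piece has the required property trivially.

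The section $\det \beta$ is a nonzerodivisor on $E$, and it divides $g$. So $g/\det\beta$ is a global map $\O_E(-u) \rightarrow \det \W$. Combining it with the complementary minors of $\beta$, we factor $g$ as
$$(\wedge^j\W)(-u) \longrightarrow \wedge^j(\O_E^{\,e-1})(-u) \longrightarrow \wedge^j\W.$$

In case (II), the homology sheaves of $\I_Y$ are $(\wedge^j\W)(-j)$, in homological degree $j-1$, for $1 \le j \le e$. Blow up so that the ideal of $(e-1)$-minors of $\beta$ becomes $\O_Y(-G)$. Then $g$ vanishes on $G$, and $\W' = \beta(\W)$ is locally free with determinant $\O_Y(-G)$. The kernel of $\beta$ is $\O_Y(G - K')$. Hence $\wedge^j\W$ is an extension of $\wedge^j\W'$ by $(\wedge^{j-1}\W')(G-K')$.

Write $\mathcal T_i = \wedge^i(\O_Y^{\,e-1})$. Complementary minors give inclusions
$$\wedge^i\W' \subseteq \mathcal T_i \subseteq (\wedge^i\W')(G).$$
Multiplication by $g$ carries the last sheaf into the first. Thus it factors through a twist of $\mathcal T_j$ on $\wedge^j\W'$, and through $\mathcal T_{j-1}(-K')$ on $(\wedge^{j-1}\W')(G-K')$.
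\end{proof}

To make an induction on dimension possible, we allow coefficients in a line bundle.

\begin{defn}
A line bundle $\L$ on $Y$ has {\it level} $a$ if $\L + aH - K_Y - \Delta$ is ample for some $\mathbb Q$-divisor $\Delta$ with simple normal crossing support and coefficients in $[0,1)$.
\end{defn}

Suppose that $\L$ has level $a$. By Lemma \ref{lem.nef} and the Kawamata--Viehweg vanishing theorem \cite[Section 9.1]{L3}, each sheaf $\M$ occurring in Lemma \ref{lem.factor} satisfies
\begin{align}
H^i(Y, \M \otimes \L(k)) = 0 \quad \text{for } i > 0 \text{ and } k \ge a + \sigma. \label{eq.KV}
\end{align}
For $\M = \O_E$, this follows from the cases of $\O_Y$ and $\O_Y(-E)$.

The notion of level is compatible with blowing up. Let $\nu: Y' \rightarrow Y$ be a log resolution of $\Delta$ and of any given ideals. Write $K_{Y'} + \Delta' = \nu^*(K_Y + \Delta)$, and put $\L' = \nu^*\L(-\lfloor \Delta' \rfloor)$. The divisor $-\lfloor \Delta' \rfloor$ is effective and exceptional, so relative vanishing gives $\mathbf{R}\nu_*\L' = \L$. Adding a small exceptional divisor to the fractional part of $\Delta'$ shows that $\L'$ again has level $a$. By the projection formula, replacing $(Y, \L)$ by $(Y', \L')$ changes neither the hypercohomology groups
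$$h^i_k(Y, \L) = \mathbb{H}^i(Y, \I_Y \otimes \L(k))$$
nor the maps between them given by forms on $\PP^r$.

\begin{proposition} \label{prop.vanishing}
Let $w = e(2t+1)$. If $\L$ has level $a$ and $\dim Y = m$, then $h^i_k(Y, \L) = 0$ for $i > 0$ and $k \ge a + \sigma + mw$.
\end{proposition}

\begin{proof}
We use induction on $m$. The case $m = 0$ is clear, since $\I_Y$ lies in degrees at most $0$. Assume that $m \ge 1$. Blow up and choose $g$ as in Lemma \ref{lem.factor}. Put $b = 2eu$, and consider
\begin{align}
g^{2e}: h^i_{k-b}(Y, \L) \longrightarrow h^i_k(Y, \L). \label{eq.mult}
\end{align}
We shall show that this map is both zero and surjective.

We have $k - b - e \ge a + \sigma$. By Lemma \ref{lem.factor} and (\ref{eq.KV}), each of the $2e$ successive multiplications by $g$ is zero on the $i$-th hypercohomology of each piece $\mathcal P[i'] \otimes \L$. There are at most $2e$ pieces, so (\ref{eq.mult}) is zero.

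Let $D \sim bH$ be the divisor of $\phi^*g^{2e}$. After blowing up, we may assume that $\Delta + D$ has simple normal crossing support. For $0 \le c \le 1$, let
$$\L_c = \L(-\lfloor \Delta + cD \rfloor).$$
Then $\L_0 = \L$, $\L_1 = \L(-D)$, and
$$\L_c + (a + cb)H - K_Y - \{\Delta + cD\} \quad \text{is ample}.$$
Since ampleness is an open condition, we may add small general multiples of the components of $D$ to $\Delta$. Then at each value of $c$ where $\L_c$ jumps, exactly one component $F$ of $D$ is added to $\lfloor \Delta + cD \rfloor$, and $F$ does not occur in $\{\Delta + cD\}$.

Thus $\L/\L(-D)$ has a filtration whose quotients are the line bundles $\L_c(F)|_F$. By adjunction, each of them has level $a + cb$, hence level $a + w$. The induction hypothesis applies to $F$, and gives $h^i_k(F, \L_c(F)|_F) = 0$. It follows that $h^i_k(Y, \L(-D)) \rightarrow h^i_k(Y, \L)$ is surjective, and this is the map (\ref{eq.mult}).
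\end{proof}

\begin{theorem} \label{thm.slope}
We have $\reg(X) \le \sigma(X) + 2r^3\sqrt d$.
\end{theorem}

\begin{proof}
The trivial bundle on $Y = \PP^r$ has level $-r$. Proposition \ref{prop.vanishing} gives $H^i(\I(k)) = 0$ for $i > 0$ and $k \ge \sigma - r + rw$. Also, $H^r(\I(k)) = 0$ for $k \ge -r$. Therefore,
$$\reg(X) \le \lceil \sigma + rw - 1 \rceil \le \sigma + r(r-1)(2r\sqrt d + 1) \le \sigma + 2r^3\sqrt d. \qedhere$$
\end{proof}

\section{Chow forms and secant lines} \label{section.chow}

We now show that if $\sigma(X)$ is close to $d$, then so is $\ell(X)$. We begin with the meaning of $\ell(L)$.

\begin{lemma} \label{lem.degree}
Let $L$ be a line, and let $\Lambda$ be a general $e$-plane containing $L$. Then $(X \cap \Lambda) \setminus L$ consists of $d - \ell(L)$ reduced points. In particular, $\ell(X) \le d$.
\end{lemma}

\begin{proof}
The points are reduced by Bertini's theorem. Suppose that $L \not\subseteq X$. The scheme $X \cap L$ is curvilinear, so its ideal in $X$ locally has $n$ generators. Hence $n$ general linear forms through $L$ generate it, and $X \cap L$ contributes exactly $\ell(L)$ to the length $d$ of $X \cap \Lambda$.

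Suppose that $L \subseteq X$, and let $E_L$ be the exceptional divisor of the blowup of $X$ along $L$. The number of points is
$$(H - E_L)^n = d - n + \deg N_{L/X} = d - n - 2 - K_X \cdot L. \qedhere$$
\end{proof}

Let $\Ch(w_1, \dots, w_e)$ be the Chow form of $X$, written as a function of $e$ vectors of $V$ (see \cite[Chapter 3]{GKZ}). It has degree $d$ in each vector, it depends only on $w_1 \wedge \dots \wedge w_e$, and it vanishes when the span of the vectors meets $X$. If an $e$-plane $\Lambda$ meets $X$ properly, with intersection cycle $\sum m_x x$, then for $w_1, \dots, w_e$ in $\Lambda$ we have
\begin{align}
\Ch(w_1, \dots, w_e) = c \prod_x \det(w_1, \dots, w_e, x)^{m_x}, \qquad c \ne 0. \label{eq.product}
\end{align}
The same holds for the Chow form of any effective cycle.

To each point $p \in \PP^r$ we attach a polynomial $\Phi_p(w_2, \dots, w_e)$. If $p \notin X$, we set $\Phi_p = \Ch(p, w_2, \dots, w_e)$.

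For $p \in X$, we take a derivative. The form $\Ch(\,\cdot\,, w_2, \dots, w_e)$ vanishes on $X$, so it defines a section of $N^*(d)$. This section annihilates the images of $w_2, \dots, w_e$ in $N(-1)$. It is therefore proportional to the section $w_2 \wedge \dots \wedge w_e$ of
$$\wedge^{e-1}(N(-1)) = N^*(H + K').$$
The latter section vanishes only in codimension two in $X \times V^{e-1}$. Hence the ratio is a regular section $\Phi$ of $\O_X((d-1)H - K')$, depending polynomially on $w_2, \dots, w_e$. It is Mumford's section of the double point divisor \cite{BM}. We let $\Phi_p$ be its value at $p$.

Let $X_p$ be the cycle in $\PP(V/p) = \PP^{r-1}$ obtained by pushing forward the blowup of $X$ at $p$ (or $X$ itself if $p \notin X$) under the projection from $p$. Apply (\ref{eq.product}) to a general $e$-plane $\Lambda$ through $p$, and differentiate at $w_1 = p$ if $p \in X$. In both cases we find that on $\Lambda$, up to a nonzero constant,
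$$\Phi_p(w_2, \dots, w_e) = \prod_{x \in (X \cap \Lambda) \setminus \{p\}} \det(p, w_2, \dots, w_e, x).$$
Thus $\Phi_p$ is the Chow form of $X_p$. In particular, it depends only on the classes of the $w_i$ in $V/p$.

\begin{lemma} \label{lem.leading}
Let $L$ be the line spanned by distinct points $p$ and $q$. For general $w_2, \dots, w_e$, the polynomial $\lambda \mapsto \Phi_p(w_2 + \lambda q, w_3, \dots, w_e)$ is nonzero and has degree at least $d - \ell(L)$.
\end{lemma}

\begin{proof}
The span $\Lambda$ of $L$ and $w_2, \dots, w_e$ is a general $e$-plane containing $L$. Its image in $\PP(V/p)$ meets $X_p$ properly, so (\ref{eq.product}) applies to $X_p$. The linear factor belonging to the image of $L$ is a nonzero constant, and every other linear factor has degree one in $\lambda$. By Lemma \ref{lem.degree}, there are at least $d - \ell(L)$ of these other factors, counted with multiplicity.
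\end{proof}

\begin{proposition} \label{prop.chow}
We have $\sigma(X) \le d - (d - \ell(X))/r$.
\end{proposition}

\begin{proof}
Let $\gamma: T \rightarrow \PP^r$ be a nonconstant morphism of degree $\tau$. Define a line bundle on $T$ by
$$\mathcal B = \begin{cases} \gamma^*\O(d) \otimes \O_T(-\gamma^{-1}(X)) & \text{if } \gamma(T) \not\subseteq X, \\ \gamma^*\O_X((d-1)H - K') & \text{if } \gamma(T) \subseteq X. \end{cases}$$
In both cases $\deg \mathcal B = d\tau - \ell(\gamma)$. Let $Q = (V \otimes \O_T)/\gamma^*\O(-1)$, a bundle of rank $r$ and degree $\tau$.

Fix a rational number $0 < \theta < 1/r$. The $\mathbb Q$-twisted bundle $Q^*\langle \theta H \rangle$ has negative degree, so it is not nef. By the Barton--Kleiman criterion \cite[Sections 6.1, 6.2]{L3}, after a finite cover of $T$ there is a line subbundle $\mathcal S \subseteq Q$ with $\deg \mathcal S > \theta\tau$. Passing to a cover does not change $\ell(\gamma)/\tau$.

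Fix general vectors $w_3, \dots, w_e$. The polynomials $\Phi_{\gamma(x)}(\,\cdot\,, w_3, \dots, w_e)$, for general $x \in T$, extend to a section
$$\Psi \in H^0(T, \mathcal B \otimes \Sym^{d'} Q^*).$$
Here $d' = d$ in the first case and $d' = d-1$ in the second. In the first case we use that each form $\Ch(\,\cdot\,, w_2, \dots, w_e)$ lies in the ideal of $X$, and so vanishes on the scheme $\gamma^{-1}(X)$.

Let $m$ be the degree of $\Psi$ in the direction of $\mathcal S$ at the generic point of $T$. Lemma \ref{lem.leading} shows that $\Psi \ne 0$ and $m \ge d - \ell(X)$. The leading coefficient of $\Psi$ in this direction is a nonzero section of
$$\mathcal B \otimes \mathcal S^{-m} \otimes \Sym^{d'-m}(Q/\mathcal S)^*.$$
Since $V$ generates $Q/\mathcal S$, evaluation at a general vector of $V$ gives a nonzero section of $\mathcal B \otimes \mathcal S^{-m}$. Therefore,
$$d\tau - \ell(\gamma) \ge m \deg \mathcal S \ge (d - \ell(X))\,\theta\tau.$$
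The assertion follows by letting $\theta$ tend to $1/r$.
\end{proof}

Combining Theorem \ref{thm.slope} and Proposition \ref{prop.chow}, we obtain our first main result.

\begin{theorem} \label{thm.secant}
Let $X \subseteq \PP^r$ be a smooth nondegenerate complex projective variety of degree $d$ and codimension at least two. Then
$$\reg(X) \le d - \frac{d - \ell(X)}{r} + 2r^3\sqrt d.$$
\end{theorem}

\section{Divisors of small degree and the regularity conjecture} \label{section.reg}

In this section we study varieties with a long secant line, and prove Theorems \ref{intro.structure} and \ref{intro.picard}. Such a line gives a pencil of small degree on a curve section. The following lemma, an adaptation of the argument in \cite[Section 4]{L2}, converts this pencil into a divisor on $X$.

\begin{lemma} \label{lem.small}
Assume that $n \ge 3$. Let $L \not\subseteq X$ be a line with $\mu = d - \ell(L) < d/4$. Then $X$ has a divisor $A$ with $0 < A \cdot H^{n-1} \le 2\mu$ and $A^2 \cdot H^{n-2} \ge 0$.
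\end{lemma}

\begin{proof}
At each point of $X \cap L$, the linear forms through $L$ span a subspace of dimension at least $n-1$ in the cotangent space of $X$. So general hyperplanes through $L$ cut out a smooth connected threefold $Z \subseteq X$, and two more cut out a smooth connected curve $C \subseteq Z$. The curve is nondegenerate in $\PP^{e+1}$, and it contains $X \cap L$ as a divisor.

The line bundle $\mathcal A = \O_C(H - X \cap L)$ has degree $\mu$. It is generated by the linear forms through $L$, which give $e \ge 2$ independent sections. Choose two independent sections $s_1, s_2$ that generate it.

Let $S$ be the generic member of the pencil of hyperplane sections of $Z$ with base locus $C$. It is a smooth surface over the field $\CC(\lambda)$, and $C \sim H$ on $S$. The bundle
$$\mathcal F = \ker\big((s_1, s_2): \O_S^2 \rightarrow \mathcal A\big)$$
has $c_1 = -H$ and $c_2 = \mu$, so $c_1^2 - 4c_2 = d - 4\mu > 0$. By Bogomolov's theorem, over the algebraic closure there is a saturated line subsheaf $\O(-B) \subseteq \mathcal F$ with
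$$(H - 2B) \cdot H > 0 \quad \text{and} \quad (H-2B)^2 \ge d - 4\mu.$$
It is the maximal destabilizing subsheaf with respect to $H$. Being unique, it is defined over $\CC(\lambda)$. The Hodge index theorem gives
$$(d - 2B \cdot H)^2 \ge d(d-4\mu) \ge (d-4\mu)^2,$$
and hence $B \cdot H \le 2\mu$.

The inclusion $\O(-B) \rightarrow \O_S^2$ is given by sections $b_1, b_2$ of $\O(B)$ with $b_1s_1 + b_2s_2 = 0$ on $C$. If $b_1$ and $b_2$ were linearly dependent, both would vanish on $C$, and we would have $B \cdot H \ge d > 2\mu$. Thus they span a pencil. Its moving part $A_S$ satisfies $A_S^2 \ge 0$ and $0 < A_S \cdot H \le 2\mu$.

The surface $S$ is the generic fiber of $\operatorname{Bl}_C Z \rightarrow \PP^1$, so every divisor class on $S$ comes from $\operatorname{Bl}_C Z$. The exceptional divisor restricts to $C \sim H$. Hence $\Pic Z \rightarrow \Pic S$ is surjective. Finally, $\Pic X = \Pic Z$ by the Grothendieck--Lefschetz theorem, and we take for $A$ a class restricting to $A_S$.
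\end{proof}

\begin{theorem} \label{thm.structure}
Assume that $d > 144r^8$. Then $\reg(X) \le d-e+1$ unless there is a line $L$ with $\ell(L) \ge d - 3r^4\sqrt d$. If such a line is not contained in $X$, and $n \ge 3$, then $X$ has a divisor $A$ with
$$0 < A \cdot H^{n-1} \le 6r^4\sqrt d \quad \text{and} \quad A^2 \cdot H^{n-2} \ge 0.$$
\end{theorem}

\begin{proof}
If $\reg(X) \ge d-e+2$, then Theorem \ref{thm.secant} gives
$$d - \ell(X) \le r(e-2) + 2r^4\sqrt d \le 3r^4\sqrt d.$$
The hypothesis on $d$ says that $3r^4\sqrt d < d/4$. So the second assertion follows from Lemma \ref{lem.small}.
\end{proof}

For varieties of Picard number one, the value of $\ell(X)$ is well below $d$.

\begin{proposition} \label{prop.rankone}
Assume that $n \ge 3$ and that $X$ has Picard number one. Then $d - \ell(X) \ge \frac14 d^{1-1/n}$. If $\Pic X$ is generated by $H$, then $d - \ell(X) \ge \frac14 d$.
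\end{proposition}

\begin{proof}
First let $L \subseteq X$. Then $K' \equiv (\ell(L) - 1)H$. The sectional genus $g$ of $X$ satisfies $K' \cdot H^{n-1} = 2g - 2 + 2d$. Since $e \ge 2$, Castelnuovo's bound gives $g \le (d-2)^2/4$. Therefore $(\ell(L) - 1)d \le d^2/2$. As $d \ge 3$, we get $\ell(L) \le \lfloor d/2 \rfloor + 1 \le 3d/4$.

Now let $L \not\subseteq X$, and suppose that $\mu = d - \ell(L) < d/4$. The divisor of Lemma \ref{lem.small} satisfies $A \equiv xH$ for some $x > 0$, and $2\mu \ge xd$. The number $A^n = x^nd$ is a positive integer. Hence $x \ge d^{-1/n}$, and $\mu \ge \frac12 d^{1-1/n}$. If $H$ generates $\Pic X$, then $x \ge 1$, which contradicts $\mu < d/4$.
\end{proof}

\begin{theorem} \label{thm.picard}
We have $\reg(X) \le d-e+1$ in each of the following cases.
\begin{enumerate}
\item $X$ has Picard number one and $d \ge r^{34}$.
\item $r \le 2n-2$ and $d > 144r^8$.
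\end{enumerate}
In particular, for each $n$, only finitely many families of smooth $n$-folds of codimension at most $n-2$ can violate Conjecture \ref{conj}.
\end{theorem}

\begin{proof}
By \cite{GLP, L1} we may assume that $n \ge 3$, so that $r \ge 5$. In case (1), we have $d > (12r^4)^6$ because $5^{10} > 12^6$. Proposition \ref{prop.rankone} then gives
$$d - \ell(X) \ge \tfrac14 d^{2/3} > 3r^4\sqrt d,$$
and Theorem \ref{thm.structure} applies.

In case (2), $\Pic X$ is generated by $H$, by the Barth--Larsen theorem \cite[Section 3.2]{L3}. Thus $d - \ell(X) \ge d/4 > 3r^4\sqrt d$, and Theorem \ref{thm.structure} applies again. The last assertion holds because smooth subvarieties of $\PP^r$ of bounded degree form finitely many families.
\end{proof}

Theorem \ref{thm.structure} also applies to varieties of any Picard number when the polarization is sufficiently divisible.

\begin{corollary} \label{cor.divisible}
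Let $X$ be a smooth projective variety of dimension $n \ge 3$, and let $P$ be an ample divisor on $X$. If $m^{n-2} > 36r^8P^n$, then every nondegenerate embedding $X \subseteq \PP^r$ by a subsystem of $|mP|$ satisfies $\reg(X) \le d-e+1$.
\end{corollary}

\begin{proof}
Hypersurfaces satisfy the bound, so we may assume that $e \ge 2$. We have $m \ge 2$, so $X$ contains no line and $d = m^nP^n > 144r^8$. The degree $A \cdot H^{n-1}$ of any divisor is divisible by $m^{n-1}$, and $m^{n-1} > 6r^4\sqrt d$ by hypothesis. The conclusion follows from Theorem \ref{thm.structure}.
\end{proof}

\begin{example}
Let $X$ be a smooth divisor of bidegree $(b,1)$ in the Segre variety $\PP^1 \times \PP^n \subseteq \PP^{2n+1}$, where $b \ge 2$. Then $d = b+n$ and $e = n+1$. A general line $\PP^1 \times \{x\}$ is $b$-secant to $X$, so $\reg(X) \ge b = d-e+1$. A general fiber $A$ of $X \rightarrow \PP^1$ is a linear space, with $A \cdot H^{n-1} = 1$ and $A^2 = 0$. Thus, for fixed $r$, the leading term $d$ in Theorem \ref{thm.secant} cannot be lowered, and the lines and divisors described in Theorem \ref{thm.structure} occur in arbitrarily large degree.
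\end{example}

\end{document}
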